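\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\fit}{\operatorname{fit}}
\newcommand{\tin}{t_{\mathrm{in}}}
\newcommand{\tout}{t_{\mathrm{out}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\title{Nearly optimal interpolation of data in $L^{m,p}(\R^n)$\\ in time $N\log N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\max\{1,n/m\}<p<\infty$ and $\eps>0$. Given values at $N$ arbitrary points of $\R^n$, we compute an interpolant whose $L^{m,p}$ seminorm is within a factor $1+\eps$ of the least possible. The algorithm uses $O(N\log N)$ operations and $O(N)$ storage, and then evaluates the interpolant at any point in $O(\log N)$ operations. Fefferman, Israel and Luli obtained these bounds for $p>n$, with a large constant in place of $1+\eps$.
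\end{abstract}

\section{Introduction}

The homogeneous Sobolev space $L^{m,p}(\R^n)$ carries the seminorm $\|F\|=\|\nabla^mF\|_{L^p(\R^n)}$, where $|\nabla^m F|$ is the Euclidean length of the tensor of $m$-th derivatives. We always assume $\max\{1,n/m\}<p<\infty$, so its elements are continuous. For a finite set $E\subset\R^n$ and $f:E\to\R$, the \emph{trace seminorm} is
\[
\|f\|_E=\inf\{\|F\| : F\in L^{m,p}(\R^n),\ F|_E=f\}.
\]
The computational form of Whitney's extension problem asks how many operations are needed to find $\|f\|_E$, together with an interpolant that nearly attains it. The bounds should depend on $N=\#E$ and not on the shape of $E$.

For $C^m(\R^n)$, Fefferman and Klartag \cite{FK} found an interpolant that is optimal up to a constant factor in $O(N\log N)$ operations. Fefferman improved the factor to $1+\eps$ for $C^2(\R^2)$ \cite{FC2}, and for all $m,n$ when whole jets are prescribed \cite{Fjets}. For $p>n$, Fefferman, Israel and Luli constructed bounded linear extension operators \cite{FIL}. They then gave an $O(N\log N)$ algorithm \cite{FILalg}, again with a constant factor.

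The range $n/m<p\le n$ is harder, because derivatives of order $m-1$ no longer have point values. Work there has centered on $L^{2,p}(\R^2)$. Carruth and Israel \cite{CI} constructed a linear extension operator for a fractal set by reducing to a problem on a tree solved in \cite{FKtree}; see also \cite{CI2,DFRS}. Yang, Yuan and Zhao \cite{YYZ} recently obtained linear extension operators for all planar sets, and a formula for the order of magnitude of $\|f\|_E$. We know of no $O(N\log N)$ algorithm for arbitrary sets when $p\le n$. For $n\geq2$ we know of none with the factor $1+\eps$, even when $p>n$.

Our main theorem gives such an algorithm in the whole range.

\begin{thm}\label{thm:main}
Fix $m,n\ge1$, $\max\{1,n/m\}<p<\infty$ and $\eps>0$. There are a constant $C=C(m,n,p,\eps)$ and a deterministic algorithm, using storage at most $CN$, with the following properties.
\begin{enumerate}
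\item Given $E\subset\R^n$ with $\#E=N\ge2$, it performs one-time work at most $CN\log N$.
\item Given $f:E\to\R$, it then computes in at most $CN$ operations a number $M$ and a description of a function $F\in C^m(\R^n)$ with
\[
F|_E=f,\qquad \|f\|_E\le\|F\|\le M\le(1+\eps)\|f\|_E .
\]
\item Given $y\in\R^n$, it returns $\partial^\alpha F(y)$ for all $|\alpha|\le m$ in at most $C\log N$ operations.
\end{enumerate}
\end{thm}

Let $F^*$ be an interpolant of least seminorm. For $p=2$ this is Duchon's polyharmonic spline \cite{Duchon}, and for $m=n=p=2$ it is the thin-plate spline.

\begin{cor}\label{cor:min}
With the same bounds on work and storage, we can also ensure that $\|F-F^*\|\le\eps\|F^*\|$.
\end{cor}

We use an idealized machine of the kind used in \cite{FK,FILalg}. It stores exact real numbers. Arithmetic, comparison, memory access, $\exp$, $\log$, rounding to an integer, and finding the smallest dyadic interval containing two nonnegative numbers each cost one operation. The program may contain constants depending on $m,n,p,\eps$. Unlike \cite{FILalg}, we do not study rounding errors, and our $F$ need not depend linearly on $f$. The constant $C$ is very large.

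We now outline the proof. The interpolant has the form $F=\sum_w\psi_wu_w$, where the $\psi_w$ are B-splines. We reach it from coarse scales to fine ones. At each scale every B-spline is split into smaller ones, and the functions $u_w$ attached to them are corrected. These are usually polynomials of high but fixed degree.

The B-splines overlap, so the corrections made by neighbors interact. However, we charge for corrections at a scale $L$ times finer than that of the B-splines, and only where $E$ has holes. Lemma \ref{lem:patch} shows that the interaction is then negligible for large $L$, even if neighbors choose their corrections independently. The problem thus becomes a convex dynamic program with states of bounded dimension.

Two obstacles remain. First, $E$ may contain tight clusters surrounded by empty annuli that span arbitrarily many scales. We cross each such annulus in one step, using an explicit function. Second, the value functions of the program can only be approximated, and the errors could accumulate over $N$ scales. We regroup the program into chains so that most approximations are only a few steps away from the input.

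Several ideas come from earlier work. Reduction to a tree, and the use of a maximal function with an exponent below $p$, appear in \cite{CI}. Unfolding overlapping partitions of unity into a tree by B-spline refinement is taken from \cite[Section 3]{YYZ}. Our chains are a variant of heavy paths \cite{ST}, and we evaluate them as in tree contraction \cite{MR}. Merging and reducing convex bodies with a schedule of accuracies is familiar from \cite{AHV}.

We take $\eps$ small and prove the theorem with $1+C\eps$ in place of $1+\eps$. We choose an integer $\ell$ large in terms of $\eps$, put $L=2^\ell$, and finally choose a large integer $K$. From now on, $C$, $c$, $\lesssim$ and $\approx$ involve only $m,n,p$. The symbols $C_\eps$ and $\lesssim_\eps$ may also involve $\eps$, but not $\ell$ or $K$. Constants in $O(\cdot)$ may involve all of these parameters. Nothing depends on $E$ or $f$.

\section{Preliminaries}

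Let $\cP$ be the polynomials of degree less than $m$, and $\cP_K$ those of degree at most $K$. Put $s=m-n/p>0$. Cubes are half-open and axis-parallel, and $\delta_Q$ is the sidelength of $Q$. A dyadic cube of \emph{generation} $t$ has sidelength $2^{-t}$. After a dilation and a translation, $\diam E\approx2^{-3\ell}$ and $E$ lies in $[C,\infty)^n$ for a large $C$.

Fix $r$ with $\max\{1,n/m\}<r<p$, and let $\cM$ be the uncentered maximal operator over cubes. For $G\in L^{m,p}(\R^n)$ we write
\[
g=|\nabla^mG|,\qquad a=(\cM g^r)^{1/r},\qquad a(Q)=\inf_Q a .
\]
Then $g\le a$ almost everywhere and $\|a\|_{L^p}\lesssim\|G\|$. By the Sobolev--Poincar\'e inequality, for each cube $Q$ there is $P\in\cP$ with
\begin{equation}\label{eq:poinc}
\sup_{9Q}|G-P|\lesssim\delta_Q^m\,a(Q).
\end{equation}

Let $\psi\in C^m(\R^n)$ be the tensor product of cardinal B-splines of degree $m+1$, supported in $[0,m+2]^n$. A \emph{node} of generation $|v|=t\ge0$ is a pair $v=(t,z)$ with $z\in\Z^n$. Set
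\[
\psi_v(y)=\psi(2^ty-z),\qquad D_\lambda(v)=2^{-t}\big(z+[-\lambda,m+2+\lambda)^n\big).
\]
We use the following standard facts \cite{dB}. The $\psi_v$ of one generation are nonnegative and sum to $1$. Those that do not vanish on a given dyadic cube of that generation form a basis, on that cube, of the polynomials of degree at most $m+1$ in each variable. Finally,
\[
\psi_v=\sum_{|w|=|v|+1}c_{vw}\psi_w,\qquad c_{vw}\ge0,\qquad\sum_vc_{vw}=1 .
\]
If $c_{vw}>0$, we call $w$ a \emph{child} of $v$ and $v$ a \emph{parent} of $w$. In that case $D_{2\lambda}(w)\subset D_\lambda(v)$. If $\Psi$ is a spline of generation at most $|w|$, then $c_w(\Psi)$ denotes the coefficient of $\psi_w$ when $\Psi$ is expanded in generation $|w|$.

Call $v$ \emph{$\Lambda$-branching} for a set $X$ if two points of $X$ lie within distance $\Lambda2^{-|v|}$ of $D_0(v)$ and are at least $2^{-|v|}/\Lambda$ apart.

\begin{lem}\label{lem:count}
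At most $C(\Lambda)\#X$ nodes are $\Lambda$-branching for $X$.
\end{lem}

\begin{proof}
Take maximal $2^{-t}$-separated subsets $X_t\subset X$, increasing with $t\in\Z$. Let $v$ be branching, and let $k$ be large in terms of $\Lambda$. Then $X_{|v|+k}$ has two distinct points within $2\Lambda2^{-|v|}$ of $D_0(v)$, and they cannot both lie in $X_{|v|-k}$. So one of them first enters the sets $X_t$ at a generation within $k$ of $|v|$. Assign $v$ to that point. Each point receives at most $C(\Lambda)$ nodes.
\end{proof}

The \emph{Z-order} on $[0,\infty)^n$ is obtained by interleaving the binary digits of the coordinates. Dyadic cubes are intervals for this order, and comparisons take $O(1)$ operations. Sort $E$ as $x_1,\dots,x_N$. The \emph{rank} of $x_i$ is the exponent of $2$ in $i$. The set $E_k$ of points of rank at least $k$ has at most $2^{-k}N$ elements. For a dyadic cube $Q$ meeting $E$, we have:
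\begin{enumerate}
\item[\textbf{(Z1)}] If $\#(E\cap Q)\ge2^k$, then $Q$ meets $E_k$. If $\#(E\cap Q)\le2^k$, then $\#(E_k\cap Q)\le1$.
\item[\textbf{(Z2)}] The largest rank in $E\cap Q$ is attained only once.
\end{enumerate}
The \emph{top} of a nonempty subset of $E$ is its point of largest rank, with ties broken by the Z-order. A balanced search tree on the sorted list returns the cardinality, top and bounding box of $E\cap Q$ in $O(\log N)$ operations. We call this a \emph{range query}.

\section{The gaps of $E$}

For $x\in E$ and $t\in\Z$, let $\Box(x,t)=3Q$, where $Q$ is the dyadic cube of generation $t$ containing $x$. A \emph{gap} with center $x$ is a maximal interval $[t^-,t^+]$ of integers on which $S=E\cap\Box(x,t)$ is constant, provided that $S\ne E$, that $x$ is the top of $S$, and that $t^+-t^-\ge\ell^2$. The gap is \emph{infinite} if $t^+=\infty$, that is, if $S=\{x\}$. We have
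\begin{equation}\label{eq:cluster}
\diam S\lesssim2^{-t^+},\qquad \dist(x,E\setminus S)\ge2^{-t^-}.
\end{equation}
Attach to the gap the annulus and the generations
\[
A=\{2^{-t^++\ell}\le|y-x|<2^{-t^--\ell}\},\qquad \tin=t^-+3\ell,\qquad \tout=t^+-3\ell .
\]
By \eqref{eq:cluster}, the sets $S$ of two gaps are disjoint or nested. If $S'\subsetneq S$, then $A'$ lies within $C2^{-t^+}$ of $x$. If $S$ and $S'$ are disjoint, then $A$ and $A'$ have outer radii at most $|x-x'|/L$. Hence the annuli of different gaps are disjoint.

Let $\cH\subset\cP$ consist of the homogeneous polynomials of degree $s$ if $s$ is an integer, and let $\cH=\{0\}$ otherwise. We will see that only the $\cH$-component of a polynomial needs to change across a gap. Consider functions
\begin{equation}\label{eq:W}
W(y)=h_W(y)\log_2\frac1{|y|}+|y|^sq\Big(\frac y{|y|}\Big),\qquad h_W\in\cH,
\end{equation}
with $q$ smooth, and put $[W]=\|\nabla^mW\|_{L^p(1/2<|y|<1)}$. Note that $\nabla^m W$ is homogeneous of degree $-n/p$.

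\begin{lem}\label{lem:cell}
There is a finite-dimensional space $\cW$ of functions \eqref{eq:W} with polynomial $q$, depending on $\eps$, on which $[\,\cdot\,]$ is a norm and which has the following property. Suppose $G$ is smooth, vanishes for $|y|\ge2^{-t}$, and equals $h\in\cH$ for $|y|\le2^{-t-T'}$. Then some $W\in\cW$ satisfies $h_W=h$ and $[W]^p\le(1+\eps)(T')^{p-1}\|G\|^p$.
\end{lem}

\begin{proof}
If $s\notin\Z$, take $\cW=\{0\}$. Otherwise $n\ge2$. Let $\phi(h)=\inf\{[W]:h_W=h\}$, the infimum being over all functions \eqref{eq:W}.

We first check that the seminorm $\phi$ is a norm. By the Poincar\'e inequality, $W$ is within $C[W]$ of some $P\in\cP$ in $L^p(1/4<|y|<1)$. Now $h_W=2^sW(\cdot/2)-W$, while $2^sP(\cdot/2)-P$ has no terms of degree $s$. Therefore the coefficients of $h_W$ are at most $C[W]$.

Choose nearly minimizing functions $W$, with polynomial $q$, for a fine net in the unit sphere of $\phi$. Their span contains, for every $h\in\cH$, a function with $h_W=h$ and $[W]^p\le(1+\eps)\phi(h)^p$. Let $\cW$ be a complement in this span of the functions with $[W]=0$.

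It remains to bound $\phi(h)$. Put $G_\sigma(y)=2^{s\sigma}G(2^{-\sigma}y)$ and
\[
W(y)=\int_\R\big(G_\sigma(y)-h(y)\mathbf 1_{\sigma>0}\big)\,d\sigma\qquad(y\ne0).
\]
The integrand has bounded support in $\sigma$, and $2^{s\sigma}W(2^{-\sigma}\cdot)=W+\sigma h$. So $W$ has the form \eqref{eq:W} with $h_W=h$. For fixed $y$, the function $\sigma\mapsto\nabla^mG_\sigma(y)$ vanishes outside an interval of length $T'$. By H\"older's inequality and scaling,
\[
[W]^p\le(T')^{p-1}\int_\R\int_{1/2<|y|<1}|\nabla^mG_\sigma|^p\,dy\,d\sigma=(T')^{p-1}\|G\|^p.\qedhere
\]
\end{proof}

Fix an explicit smooth cutoff $\theta$, equal to $1$ on $B(0,1/2)$ and supported in $B(0,1)$. Put $\theta_t=\theta(2^t\cdot)$. Consider a finite gap, with coordinates centered at $x$. Let $b=\tin+\ell$ and $T=\tout-\tin-2\ell$. For $W\in\cW$ and $h=h_W$, define the \emph{transition}
\begin{equation}\label{eq:U}
U=(\theta_b-\theta_{b+T})\frac{W-bh}{T}+\theta_{b+T}\,h=\frac1T\sum_{i=b}^{b+T-1}2^{-si}Z(2^i\cdot),
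\end{equation}
where $Z=(\theta_0-\theta_1)W+\theta_1h$ is smooth and supported in $B(0,1)$. The sum telescopes because $2^{-si}W(2^i\cdot)=W-ih$. We have
\[
U=0\ \text{ for }|y|\ge2^{-\tin-\ell},\qquad U=h\ \text{ for }|y|\le2^{-\tout+\ell-1}.
\]
Between these radii lie $T+1$ dyadic annuli. On all but the first and last, $\int|\nabla^mU|^p$ equals $T^{-p}[W]^p$. On those two it is $\lesssim_\eps T^{-p}[W]^p$. Since $T\ge\ell^2-8\ell$,
\begin{equation}\label{eq:Uen}
(1-\eps)T^{1-p}[W]^p\le\|U\|^p\le(1+\eps)T^{1-p}[W]^p .
\end{equation}

\begin{lem}\label{lem:straight}
Every $f:E\to\R$ has a smooth extension $G$ with $\|G\|^p\le(1+C\eps)\|f\|_E^p$ and the following properties.
\begin{enumerate}
\item $G$ equals some $P_0\in\cP$ outside $B(x_1,1/L)$.
\item For each finite gap there are $P\in\cP$ and a transition $U$ with $G=P+U$ for $2^{-\tout-\ell}\le|y-x|\le2^{-\tin+\ell}$.
\item For each infinite gap, $G$ equals some $P\in\cP$ on $B(x,2^{-\tin+\ell})$.
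\end{enumerate}
\end{lem}

\begin{proof}
Start with a smooth extension $G$ with $\|G\|^p\le(1+\eps)\|f\|_E^p$. One is obtained by mollifying a minimizer and correcting its values on $E$. We will modify $G$ in disjoint regions.

Fix a finite gap and take $x=0$. Let $B_t=B(0,2^{-t})$ and $A_t=B_t\setminus B_{t+1}$. Put $\alpha_t=\|a\|_{L^p(A_t)}$ if $A_t\subset A$, and $\alpha_t=0$ otherwise. For $A_t\subset A$, \eqref{eq:poinc} gives $P_t\in\cP$ with $\sup_{B_t}|G-P_t|\lesssim2^{-st}\alpha_t$. On $A_t$, the intermediate derivatives of a function are controlled in $L^p$ by the function and its $m$-th derivatives. Hence, for every $P\in\cP$,
\begin{equation}\label{eq:cut}
\|\nabla^m(\theta_t(G-P))\|_{L^p(A_t)}\lesssim\alpha_t+2^{st}\sup_{B_t}|P-P_t| .
\end{equation}
Let $\sigma>0$ be the distance from $s$ to $\Z\setminus\{s\}$, and let $\beta_t=\sum_i2^{-\sigma|t-i|}\alpha_i$. Then $\sum_t\beta_t^p\lesssim\int_Aa^p$. So we can choose $t_1\in[t^-+\ell,t^-+2\ell)$ and $t_2\in[t^+-2\ell,t^+-\ell)$ with
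\[
\beta_{t_1}^p+\beta_{t_2}^p\lesssim\ell^{-1}\int_Aa^p .
\]
Write $P_{t_2}-P_{t_1}=P^-+h+P^+$, where the three terms contain the degrees below $s$, equal to $s$, and above $s$. The coefficients of degree $k$ in $P_{t+1}-P_t$ are $\lesssim2^{(k-s)t}(\alpha_t+\alpha_{t+1})$. Summing over $t_1\le t<t_2$ gives
\[
2^{st_1}\sup_{B_{t_1}}|P^-|\lesssim\beta_{t_1},\qquad 2^{st_2}\sup_{B_{t_2}}|P^+|\lesssim\beta_{t_2}.
\]
Put $P=P_{t_1}+P^-$, so that $P+h=P_{t_2}-P^+$. By \eqref{eq:cut}, the function $G^\flat=(\theta_{t_1}-\theta_{t_2})(G-P)+\theta_{t_2}h$ satisfies
\[
\|G^\flat\|^p\le\sum_{t_1<t<t_2}\int_{A_t}g^p+C\ell^{-1}\int_Aa^p .
\]
Apply Lemma \ref{lem:cell} to $G^\flat$, with $T'=t_2+1-t_1\le(1+C/\ell)T$. By \eqref{eq:Uen}, we obtain a transition with $h_W=h$ and $\|U\|^p\le(1+C\eps)\|G^\flat\|^p$. Replace $G$ by
\[
G+(\theta_{t_1}-\theta_{t_2})(P+U-G).
\]
We have $U=0$ on $A_{t_1}$ and $U=h$ on $A_{t_2}$, so \eqref{eq:cut} applies on these two annuli. The replacement therefore increases $\|G\|^p$ by at most $C(\eps+\ell^{-1})\int_Aa^p$.

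For an infinite gap, choose $t_1$ in the same way. Let $P=P_{t_1}+G(x)-P_{t_1}(x)$, and replace $G$ by $G+\theta_{t_1}(P-G)$. For Property 1, center at $x_1$ and take $A=B_\ell\setminus B_{2\ell}$. Choose $t_1\in[\ell,2\ell)$ with $\alpha_{t_1}^p\le\ell^{-1}\int_Aa^p$, and replace $G$ by $P_{t_1}+\theta_{t_1}(G-P_{t_1})$. In both cases \eqref{eq:cut} bounds the increase by $C\ell^{-1}\int_Aa^p$.

None of these changes affects $G|_E$. The annuli are disjoint and $\int a^p\lesssim\|G\|^p$, so the lemma follows.
\end{proof}

\section{Constructing the interpolant}

A node $w$ is \emph{near} if $D_{m+6}(w)$ meets $E$. The \emph{fine cubes} of $w$ are the dyadic cubes of sidelength $2^{-|w|}/L$ contained in $D_0(w)$.

Fix a large integer $k_0=k_0(m,n)$. A dyadic cube $Q$ is \emph{full} if $E$ meets every dyadic subcube of sidelength $2^{-k_0}\delta_Q$, and is \emph{porous} otherwise. For a full cube, let $E_Q$ consist of the top of $E$ in each of these subcubes. By Markov's inequality, we can choose $k_0$ so that
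\begin{equation}\label{eq:norming}
\sup_Q|P|\le2\max_{E_Q}|P|\qquad(P\in\cP).
\end{equation}
A full cube with a porous child is \emph{borderline}. Let $\cF$ be the family of porous or borderline fine cubes of near nodes.

Each $Q\in\cF$ contains a cube of sidelength $\approx\delta_Q$ on which $\delta_Q\lesssim\dist(\cdot,E)\lesssim L\delta_Q$. A point lies in at most $C\ell$ of these smaller cubes. Hence
\begin{equation}\label{eq:carl}
\sum_{Q\in\cF}|Q|\inf_Q\varphi\lesssim\ell\int\varphi\qquad(\varphi\ge0).
\end{equation}
Test $\sum b_Q\mathbf 1_Q$ against $\varphi_0\in L^{p'}$, use H\"older's inequality, and apply \eqref{eq:carl} to $(\cM\varphi_0)^{p'}$. This gives, for any $b_Q\ge0$,
\begin{equation}\label{eq:carl2}
\Big\|\sum_{Q\in\cF}b_Q\mathbf 1_Q\Big\|_{L^p}\lesssim\ell\Big(\sum_{Q\in\cF}|Q|\,b_Q^p\Big)^{1/p}.
\end{equation}

For smooth functions $d$ and $u$, define
\begin{align*}
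|d|_Q&=\max_{0\le k<m}\delta_Q^{k-m}\sup_Q|\nabla^kd|,\\
\fit_Q(u)&=\max\Big\{\sup_Q|\nabla^mu|,\ \delta_Q^{-m}\max_{E_Q}|u-f|\Big\},\\
R_w(u,d)&=\sum_{Q\text{ porous}}|Q|\,|d|_Q^p+\sum_{Q\text{ borderline}}|Q|\,\fit_Q(u)^p .
\end{align*}
Both sums run over the fine cubes of $w$. Note that $R_w$ is convex in $(u,d)$.

Let $J$ be so large that no dyadic cube of generation at least $J$ is full. A \emph{field} consists of $P_0\in\cP$ and a smooth function $u_w$ on the closure of $D_0(w)$ for each node with $|w|\le J$. Its \emph{increments} are $d_w=u_w-P_0$ for $|w|=0$, and $d_w=u_w-\sum_vc_{vw}u_v$ for $|w|>0$. We require $d_w=0$ unless $w$ is near.

\begin{lem}[The Patching Lemma]\label{lem:patch}
For any field, the function $F=\sum_{|w|=J}\psi_wu_w$ satisfies
\[
\|F\|\le\Big(\sum_{|w|=J}\int\psi_w|\nabla^mu_w|^p\Big)^{1/p}+\frac{C\ell}L\Big(\sum_wR_w(u_w,d_w)\Big)^{1/p}.
\]
\end{lem}

\begin{proof}
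Put $X_{-1}=0$ and
\[
X_t=\sum_{|w|=t}\big(\nabla^m(\psi_wu_w)-\psi_w\nabla^mu_w\big).
\]
By Jensen's inequality, the first term in the lemma bounds $\|\nabla^mF-X_J\|_{L^p}$. So it suffices to bound $X_J$. The refinement identity gives
\[
X_t-X_{t-1}=\sum_{|w|=t}\big(\nabla^m(\psi_wd_w)-\psi_w\nabla^md_w\big).
\]
In each term of the Leibniz expansion, at least one derivative falls on $\psi_w$. Let $Q$ be a dyadic cube of sidelength $2^{-t}/L$. Since $|\nabla^k\psi_w|\lesssim(L\delta_Q)^{-k}$, we get
\begin{equation}\label{eq:X1}
|X_t-X_{t-1}|\lesssim L^{-1}\sum_w|d_w|_Q\quad\text{on }Q.
\end{equation}
Here and below, $w$ runs over the boundedly many nodes having $Q$ as a fine cube.

Suppose now that $Q$ is full, and fix one such node $w'$. Because $\sum\psi_w=1$, the value of $X_t$ on $Q$ does not change if we subtract $u_{w'}$ from every $u_w$. Taylor's theorem and \eqref{eq:norming} give $|u_w-u_{w'}|_Q\lesssim\fit_Q(u_w)+\fit_Q(u_{w'})$. Hence
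\begin{equation}\label{eq:X2}
|X_t|\lesssim L^{-1}\sum_w\fit_Q(u_w)\quad\text{on }Q.
\end{equation}

Given $y$, consider the last $t\ge0$ for which the dyadic cube of sidelength $2^{-t}/L$ containing $y$ is full. That cube is borderline, and the later ones are porous. Use \eqref{eq:X2} at this $t$ and \eqref{eq:X1} afterwards. If there is no such $t$, use \eqref{eq:X1} throughout. We obtain $|X_J|\lesssim L^{-1}\sum_{Q\in\cF}b_Q\mathbf 1_Q$, where $\sum|Q|b_Q^p\lesssim\sum_wR_w(u_w,d_w)$. Now apply \eqref{eq:carl2}.
\end{proof}

\section{Step I of choosing the $u_w$: Chains}

Call a node $v$ \emph{open} if $D_2(v)$ meets $E$, and \emph{closed} otherwise. The \emph{top} of an open node is the top of $E\cap D_4(v)$. Recall that $D_4(w)\subset D_2(v)$ when $w$ is a child of $v$. Thus parents of open nodes are open, and children of open nodes are near. Moreover, if an open descendant of $v$ has the same top as $v$, then so does every node between them.

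We define certain nodes, called \emph{entries}, and for each entry a finite sequence of \emph{links}, called its \emph{chain}. The \emph{initial} entries are the near nodes of generation $0$. Every chain begins with a \emph{first link}, which leads to the spline $\psi_e$ of its entry $e$. If $e$ is closed, we call it a \emph{leaf}, and its chain stops there.

Suppose $e$ is open, with top $x$. For $t\ge|e|$, let
\[
\Psi_t=\sum c_w(\psi_e)\psi_w ,
\]
where the sum runs over the open nodes $w$ of generation $t$ with top $x$. The support of $\Psi_t$ lies within $C2^{-t}$ of $x$. The chain stops when it reaches a zero spline. Having reached $\Psi_t\ne0$, it continues as follows.
\begin{itemize}
\item If $t=\tin$ for an infinite gap with center $x$, the chain stops.
\item If $t=\tin$ for a finite gap with center $x$, the next link is a \emph{jump} to $\Psi_{\tout}$.
\item Otherwise the next link is \emph{ordinary} and leads to $\Psi_{t+1}$. We have
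\[
\Psi_t=\Psi_{t+1}+\sum_{|w|=t+1}\gamma_w\psi_w,\qquad\gamma_w\ge0 .
\]
The nodes with $\gamma_w>0$ are the \emph{exits} of the link, and we declare them to be entries. Each exit is closed or satisfies $x\notin D_4(w)$.
\end{itemize}

Consider a gap with center $x$ and a generation in $[\tin,\tout]$. By \eqref{eq:cluster}, if an open node of this generation has top $x$, so do all its parents. Such a node is therefore not an entry. In particular, every chain stops. Also by \eqref{eq:cluster}, the open descendants in this generation of the nodes of $\Psi_{\tin}$ all have top $x$. So $\Psi_{\tin}-\Psi_{\tout}$ is a nonnegative combination of B-splines of closed nodes.

\begin{lem}\label{lem:size}
Each open node occurs in at most $C$ chains. There are $O(N)$ links in all, and the chain of $e$ has $O(1+\#(E\cap D_2(e)))$ links. The chains can be constructed in $O(N\log N)$ operations.
\end{lem}

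\begin{proof}
Suppose a node with top $x$ occurs in the chains of $e$ and $e'$, and that $|e'|-|e|$ exceeds a large constant. Since $e'$ is an exit, it has a parent $v$ whose top $x'$ is preferred to $x$. The sets $D_0(v)$ and $D_0(e)$ intersect, so $x'\in D_4(v)\subset D_4(e)$. This contradicts the fact that $e$ has top $x$. So the entries in question belong to boundedly many generations. Each of them has $x$ in its set $D_4$, and the first claim follows.

Next, suppose an ordinary link starts at $\Psi_t$, and let $v$ be a node occurring in $\Psi_t$. If $E\cap\Box(x,t-\ell^2)$ had diameter less than $2^{-t-\ell^2}$, then $x$ would be its top and $[t-\ell^2,t+\ell^2]$ would lie in a gap with center $x$. We would have $\tin<t<\tout$, which is impossible. So $v$ is $\Lambda$-branching for $E$, with $\Lambda=C2^{\ell^2}$. Once $t-|e|$ exceeds a bound depending on $\ell$, it is also $\Lambda$-branching for $E\cap D_2(e)$. Lemma \ref{lem:count} now bounds the number of ordinary links, both in total and in one chain. Each jump follows an ordinary link, and each ordinary link has boundedly many exits. This proves the second claim.

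We construct the chains in order of the generation of their entries, keeping the entries in a search tree. Each link needs $O(1)$ range queries. These find the open nodes, their tops, the porous and borderline fine cubes, and the sets $E_Q$. They also decide whether $t-3\ell$ is the left endpoint of a gap with center $x$. If it is, the bounding box of $S$ determines $t^+$ in $O(1)$ operations. Finally, each coefficient of $\Psi_{\tout}$ is found in $O(1)$ operations by expanding $\Psi_{\tin}$ in B-splines on a single dyadic cube of generation $\tout$.
\end{proof}

We now attach polynomials and costs to a chain. It receives an \emph{incoming} polynomial in $\cP_K$. Each link replaces the current polynomial $u'$ by a new one $u\in\cP_K$, under the following rules.
\begin{itemize}
\item A first or ordinary link leading to a spline $\Psi$ of generation $t$ costs
\begin{equation}\label{eq:cost1}
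L^{-1}\sum_{|w|=t}c_w(\Psi)R_w(u,u-u').
\end{equation}
For a leaf $e$, we add $\int\psi_e|\nabla^mu|^p$.
\item If the link leads to $\Psi_{\tin}\ne0$ for a gap with center $x$, we require $u\in\cP$. If that gap is infinite, we also require $u(x)=f(x)$.
\item A jump chooses $W\in\cW$ and sets $u=u'+h_W(\cdot-x)$. It costs
\begin{equation}\label{eq:cost2}
(1+\eps)\big(\Psi_{\tin}(x)+L^{-1/2}\kappa\big)\,T^{1-p}[W]^p,\qquad \kappa=\sum_{|w|=\tin}c_w(\Psi_{\tin}).
\end{equation}
\end{itemize}

Define \emph{masses} by $\mu_e=1$ for initial entries, and otherwise by $\mu_w=\sum\mu_e\gamma_w$. The sum runs over the links having $w$ as an exit, and $e$ is the entry of the chain containing the link.

A \emph{plan} consists of $P_0\in\cP$ and admissible choices along all the chains. Initial entries receive $P_0$. Any other entry $w$ receives the average $\mu_w^{-1}\sum\mu_e\gamma_wu'$, where $u'$ is the polynomial held before the link in question. The \emph{cost of the plan} is the sum over all entries $e$ of $\mu_e$ times the costs of the links in the chain of $e$.

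A plan determines four kinds of \emph{pieces} $(\Psi,u)$:
\begin{enumerate}
\item $(\psi_v,P_0)$, for each node $v$ of generation $0$ that is not near;
\item $(\mu_e\psi_e,u)$, for each leaf $e$ with polynomial $u$;
\item $(\mu_e(\Psi_{\tin}-\Psi_{\tout}),\,u'+U)$, for each jump, where $U$ is the transition given by $W$;
\item $(\mu_e\Psi_{\tin},u)$, for each chain that stops at an infinite gap.
\end{enumerate}

\begin{lem}\label{lem:plan}
The splines of the pieces sum to $1$. The function $F=\sum\Psi u$, summed over the pieces, satisfies $F|_E=f$ and $\|F\|\le(1+\eps)\Gamma^{1/p}$, where $\Gamma$ is the cost of the plan.
\end{lem}

\begin{proof}
We carry out the plan one generation at a time. At generation $t$ we hold pairs $(\Psi,u)$ in which the splines $\Psi$ have nonnegative coefficients and sum to $1$. They are the pieces completed so far, together with one pair for each chain in progress, whose spline is weighted by $\mu_e$. Define $u_w=\sum c_w(\Psi)u$ for $|w|=t$. Observe that
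\begin{equation}\label{eq:mass}
\sum c_w(\Psi)=1 .
\end{equation}

To pass to the next generation, we first split off the exits and merge the pairs belonging to the same exit by averaging. This does not affect the averages $\sum c_w(\Psi)u$. Then we change the polynomials as the links prescribe. During a jump we keep the spline $\Psi_{\tin}$ whole, and add the term of index $i$ in \eqref{eq:U} at generation $i-\ell+1$. At generation $\tout$ we split off the piece of the third kind. This is consistent with the plan because $U=h_W(\cdot-x)$ on the support of $\Psi_{\tout}$.

For large $J$, the $u_w$ form a field, and $F$ is the function in Lemma \ref{lem:patch}. At a point $x\in E$, the only pieces with $\Psi(x)\neq0$ are those of the fourth kind with center $x$. So $F(x)=f(x)$.

By convexity and \eqref{eq:mass},
\[
R_w(u_w,d_w)\le\sum c_w(\Psi)R_w(u,u-u'),
\]
where $u-u'$ is the change just made in the pair $(\Psi,u)$. Completed pieces contribute nothing, since they do not change and their nodes have no full fine cubes. After division by $L$, first and ordinary links contribute \eqref{eq:cost1} times $\mu_e$.

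During a jump there are no full fine cubes either, by \eqref{eq:cluster}. Each of the $T$ changes is supported in boundedly many fine cubes $Q$, and satisfies $|Q|\,|u-u'|_Q^p\lesssim_\eps T^{-p}[W]^p$. After division by $L$, the jump thus contributes at most $C_\eps L^{-1}\mu_e\kappa T^{1-p}[W]^p$. Moreover,
\begin{equation}\label{eq:flat}
|\Psi_{\tin}-\Psi_{\tin}(x)|\lesssim\kappa/L\quad\text{on the support of }U .
\end{equation}
By \eqref{eq:Uen}, for large $L$ the cost \eqref{eq:cost2} times $\mu_e$ covers both this contribution and the integral $\int\Psi|\nabla^mu|^p$ of the piece produced by the jump.

Finally, $\sum_{|w|=J}\int\psi_w|\nabla^mu_w|^p\le\sum\int\Psi|\nabla^mu|^p$ by convexity. Altogether,
\[
\sum_{|w|=J}\int\psi_w|\nabla^mu_w|^p+\frac1L\sum_wR_w(u_w,d_w)\le\Gamma .
\]
Lemma \ref{lem:patch} gives $\|F\|\le(1+C\ell L^{1/p-1})\Gamma^{1/p}$. Since $p>1$, this suffices for large $\ell$.
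\end{proof}

\section{Bounding the value of the program}

We define a function $V_e$ on $\cP_K$ for each entry, starting with the latest generations. Given an incoming polynomial $u_0$, let $V_e(u_0)$ be the minimum, over the choices along the chain of $e$, of
\begin{equation}\label{eq:bell}
\sum_{\text{links}}\Big(\text{cost of the link}+\sum_{\text{exits }w}\gamma_wV_w(u')\Big).
\end{equation}
As before, $u'$ is the polynomial held before the link. Put
\[
V_*=\min_{P_0\in\cP}\sum_{e\text{ initial}}V_e(P_0).
\]

\begin{lem}\label{lem:value}
If $K$ is large enough in terms of $\eps$ and $\ell$, then $V_*\le(1+C\eps)\|f\|_E^p$.
\end{lem}

\begin{proof}
Take $G$ from Lemma \ref{lem:straight}, and let $g$ and $a$ now refer to this function. Choose $\zeta\in C_c^\infty(B(0,1))$ with $\zeta*P=P$ for all $P\in\cP$ and $\|\zeta\|_{L^1}\le1+\eps$. To find $\zeta$, take a highly concentrated probability density and cancel its small moments with fixed bump functions. Let $G_t$ be the convolution of $G$ with the $L^1$-normalized dilate of $\zeta$ of radius $2^{-t}/L$. By \eqref{eq:poinc}, for each dyadic cube $Q$ of sidelength $2^{-t}/L$,
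\begin{equation}\label{eq:moll}
|G_t-G_{t-1}|_Q+\sup_Q|\nabla^mG_t|+\delta_Q^{-m}\sup_Q|G_t-G|\lesssim_\eps a(Q).
\end{equation}
Call a polynomial $u$ \emph{good} for a node $w$ of generation $t$ if, for every fine cube $Q$ of $w$,
\[
|u-G_t|_Q+\sup_Q|\nabla^m(u-G_t)|\le C_\eps a(Q).
\]
If $u$ is good for a near node $w$, and $u'$ is good for $w$ or for a parent of $w$, then \eqref{eq:moll} gives
\begin{equation}\label{eq:good}
R_w(u,u-u')\lesssim_\eps\sum|Q|\,a(Q)^p,
\end{equation}
where the sum runs over the fine cubes of $w$ that belong to $\cF$.

We now make choices along the chains that are good for all the nodes involved. At a gap we use the polynomial $P$ of Lemma \ref{lem:straight} at generation $\tin$, and for a jump we use the function $W$ of that lemma. To see that $P$ is good at generation $t=\tin$, note that $G_t=P$ on all the relevant fine cubes, except for boundedly many near $x$. For such a cube $Q$, we have $G=P$ on a cube of comparable size at distance $\lesssim\delta_Q$. So $|G-P|\lesssim\delta_Q^ma(Q)$ on $9Q$, by \eqref{eq:poinc} applied to a dilate of $Q$, and goodness follows. In the same way, $P+h_W(\cdot-x)$ is good at generation $\tout$, and $P_0$ is good for the initial entries. At an infinite gap, $P(x)=G(x)=f(x)$, as required.

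For any other link, let $\Psi$ be the spline it leads to, of generation $t$. Enclose the support of $\Psi$ in a cube $Q^*$ of sidelength $C2^{-t}$. Subtract from $G_t$ the polynomial given by \eqref{eq:poinc} for $Q^*$, rescale to the unit cube, and normalize by $2^{-tm}a(Q^*)$. The result is bounded in $C^{m+1}$ in terms of $\eps$ and $L$, so it lies in a fixed compact subset of $C^m$. Hence for large $K$ there is $u\in\cP_K$ with
\begin{equation}\label{eq:jackson}
\sup_{Q^*}|\nabla^k(u-G_t)|\le L^{-1}(2^{-t}/L)^{m-k}a(Q^*)\qquad(0\le k\le m).
\end{equation}
This $u$ is good.

These choices do not depend on the incoming polynomial, and every polynomial passed to an exit is good for one of its parents. Unwinding \eqref{eq:bell}, we see that $V_*$ is at most the sum of the resulting bounds for the link costs, weighted by the masses. By \eqref{eq:mass}, \eqref{eq:good} and \eqref{eq:carl}, the terms \eqref{eq:cost1} contribute at most $C_\eps\ell L^{-1}\|G\|^p$.

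Let $e$ be a leaf of generation $t$. Use \eqref{eq:jackson}, Jensen's inequality for the convolution, and the bound $|\nabla\psi_e|\lesssim2^t$. They give
\[
\int\psi_e|\nabla^mu|^p\le(1+C\eps)\int\psi_e\,g^p+\frac{C_\eps}L\int_{D_1(e)}a^p .
\]
A leaf is near and closed, so $\dist(\cdot,E)\approx2^{-t}$ on $D_1(e)$. The sets $D_1(e)$ therefore have bounded overlap.

For a jump, we have $g=|\nabla^mU|$ and $\Psi_{\tout}=0$ on the support of $\nabla^mU$. By \eqref{eq:Uen} and \eqref{eq:flat}, its cost is at most
\[
(1+C\eps)\int(\Psi_{\tin}-\Psi_{\tout})\,g^p+CL^{-1/2}\kappa\int_Ag^p .
\]
By \eqref{eq:mass}, the sum of $\mu_e\kappa$ over the jumps across one gap is at most $C$. The annuli $A$ are disjoint, and the splines of the pieces sum to $1$. Adding up all the terms gives
\[
V_*\le\big(1+C\eps+C_\eps\ell L^{-1}+CL^{-1/2}\big)\|G\|^p .
\]
For large $\ell$ this proves the lemma.
\end{proof}

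\section{Step II of choosing the $u_w$: Minimizing the cost}

Replace $f$ by $\lambda f$ and regard $\lambda\in\R$ as one more variable. Then every constraint is linear, and every cost is a sum of $p$-th powers of seminorms. In particular, $V_e^{1/p}$ is a seminorm on $\cP_K\times\R$.

A seminorm is \emph{polyhedral of size $M$} if it is given as the maximum of the absolute values of $M$ linear functionals. Apart from the point values in $\fit_Q$, which are already polyhedral, the link costs involve only translates and dilates of finitely many fixed seminorms on $\cP_K$ and $\cW$. We replace these once and for all by polyhedral majorants that exceed them by a factor at most $1+\eps$.

\begin{lem}\label{lem:poly}
Fix $d$. Let $Y\subset\R^d$ be a subspace and $\pi:Y\to\R^d$ a linear map. Let $\|y\|=(\sum_{i\le d}\|y\|_i^p)^{1/p}$, where the $\|\cdot\|_i$ are polyhedral of size at most $M$. Define $\cN(z)=\min\{\|y\|:\pi y=z\}$ on $\pi Y$. Given $0<\eta<1/2$, we can compute in $(M/\eta)^{C(d)}$ operations a polyhedral seminorm $\widetilde\cN$ of size $\eta^{-C(d)}$ with
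\[
\cN\le\widetilde\cN\le(1+\eta)\cN .
\]
Given $z\in\pi Y$, we can find within the same bound a vector $y$ with $\pi y=z$ and $\|y\|\le\widetilde\cN(z)$.
\end{lem}

\begin{proof}
By linear algebra, we may divide $Y$ by the kernel of $\|\cdot\|$, and divide $\pi Y$ by the image of that kernel. Among the given functionals, choose a basis of $Y^*$ whose determinant has maximal absolute value. By Cramer's rule, in these coordinates $\|y\|$ is comparable to the maximum norm, with constants depending on $d$.

List the points $y_j$ of a grid of mesh $c(d)\eta$ that satisfy $\|y_j\|\le1$. Their convex hull contains the ball $\{\|y\|\le(1+\eta)^{-1}\}$. Let $\widetilde\cN$ be the gauge of the convex hull of the points $\pi y_j$. Its facets are found by testing all subsets of at most $d$ of these points. A similar search writes any given $z$ as $\sum\lambda_j\pi y_j$ with $\lambda_j\ge0$ and $\sum\lambda_j=\widetilde\cN(z)$. Take $y=\sum\lambda_jy_j$.
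\end{proof}

We evaluate \eqref{eq:bell} by a sequence of \emph{reductions}, each of which is one application of Lemma \ref{lem:poly} with $d=O(1)$. For each link, one reduction expresses the corresponding term of \eqref{eq:bell} as a function of $(u',u,\lambda)$. It uses the approximations to $V_w$ already computed for the exits, and eliminates $W$ in the case of a jump. We then combine the links of a chain along a balanced binary tree. Each combination adds two functions and minimizes over the polynomial they share. One further reduction eliminates the last polynomial and yields an approximation $\widetilde V_e$ to $V_e$. A final reduction yields an approximation $\widetilde V_*$ to $V_*$.

The \emph{height} of a reduction is one more than the largest height of the reductions whose output it uses, and is $1$ if there are none. We perform a reduction of height $H$ with accuracy $\eta=\eps/H^2$. Heights increase strictly along every sequence of dependent reductions, and $\prod_H(1+\eps/H^2)\le1+C\eps$. Thus, at $\lambda=1$,
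\begin{equation}\label{eq:approx}
\widetilde V_*\le(1+C\eps)V_* .
\end{equation}
A reduction of height $H$ takes $O(H^q)$ operations and storage, for a fixed $q=O(1)$. The next lemma therefore shows that the whole computation takes $O(N)$.

\begin{lem}\label{lem:height}
For every fixed $q$, the sum of $H^q$ over all reductions is $O(N)$.
\end{lem}

\begin{proof}
Let $H(e)$ be the height of the reduction producing $\widetilde V_e$. We claim that
\begin{equation}\label{eq:height}
H(e)=O(k^2)\qquad\text{if }k\geq 1\text{ and }\#(E\cap D_2(e))\le2^k .
\end{equation}
Consider entries $e=e_0,e_1,e_2,\dots$, each an exit in the chain of the one before. By Lemma \ref{lem:size}, each of their chains has $O(2^k)$ links, and so adds $O(k)$ to the height. It remains to show that the sequence has length $O(k)$.

The tops of the open entries $e_i$ with $i\ge1$ are distinct, lie in $D_2(e)$, and have nonincreasing ranks. Each set $D_2$ or $D_4$ is a union of boundedly many dyadic cubes. By \textbf{(Z1)}, at most $C$ of the tops have rank at least $k$. If $e_i$ is the first entry whose top has a given rank, then all later tops lie in $D_4(e_i)$. By \textbf{(Z2)}, at most $C$ of them have that rank. This proves \eqref{eq:height}.

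Now let $w$ be an exit with $\#(E\cap D_2(w))\ge C2^k$. By \textbf{(Z1)}, $D_2(w)$ contains a point $y\in E_k$. Let $x$ be the top belonging to a chain from which $w$ exits. Then $x$ is preferred to $y$, so $x\in E_k$. Also $x\notin D_4(w)$, so $|x-y|\approx2^{-|w|}$. Thus $w$ is $C$-branching for $E_k$. By Lemma \ref{lem:count}, there are $O(2^{-k}N)$ such exits. There are only $O(1)$ initial entries, and $O(N)$ entries in all. Together with \eqref{eq:height}, this gives $\sum_eH(e)^{2q}=O(N)$.

Let $H_i$ be the height of the reduction for the link $i$. Each entry is an exit of $O(1)$ links, so $\sum_iH_i^{2q}=O(N)$. Finally, consider a chain with $\nu$ links. Level $j$ of its binary tree has $O(2^{-j}\nu)$ reductions, which involve disjoint sets of links. Each has height at most $j$ plus the largest $H_i$ among its links. By the Cauchy--Schwarz inequality, the sum of $H^q$ over this tree is at most a constant times
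\[
\sum_{j\ge0}\Big(2^{-j}\nu j^q+(2^{-j}\nu)^{1/2}\Big(\sum_iH_i^{2q}\Big)^{1/2}\Big)=O\Big(\nu+\sum_iH_i^{2q}\Big),
\]
where $i$ runs over the links of the chain. Summing over the chains proves the lemma.
\end{proof}

We obtain a plan by setting $\lambda=1$ and running through the reductions backwards, using the last assertion of Lemma \ref{lem:poly}. First we find $P_0$ with $\sum_{e\text{ initial}}\widetilde V_e(P_0)\le\widetilde V_*$. Then we treat the entries in order of increasing generation. When we reach $e$, its incoming polynomial $\bar u_e$ is known. We find choices along its chain such that
\[
\sum_{\text{links}}\Big(\text{cost of the link}+\sum_{\text{exits }w}\gamma_w\widetilde V_w(u')\Big)\le\widetilde V_e(\bar u_e).
\]
Multiply by $\mu_e$ and sum over $e$. Since $\widetilde V_w$ is convex, $\sum\mu_e\gamma_w\widetilde V_w(u')\ge\mu_w\widetilde V_w(\bar u_w)$. All terms involving noninitial entries therefore cancel, and the cost of the plan satisfies
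\begin{equation}\label{eq:plancost}
\Gamma\le\widetilde V_* .
\end{equation}
By Lemma \ref{lem:height}, this stage also takes $O(N)$ operations.

\section{Proof of Main Theorem}

In the one-time work we sort $E$, construct the chains and masses, sort the entries by generation, and build the search structure described below. By Lemma \ref{lem:size}, this takes $O(N\log N)$ operations.

Given $f$, we compute $\widetilde V_*$ and a plan in $O(N)$ operations. Let $F$ be the function of Lemma \ref{lem:plan}, and put $M=(1+\eps)\widetilde V_*^{1/p}$. Then $F\in C^m(\R^n)$ and $F|_E=f$. By Lemma \ref{lem:plan}, \eqref{eq:plancost}, \eqref{eq:approx} and Lemma \ref{lem:value},
\[
\|f\|_E\le\|F\|\le M\le(1+C\eps)\|f\|_E .
\]

It remains to answer queries. Write $F=P_0+\sum\Psi\,(u-P_0)$, where the sum runs over the $O(N)$ pieces of the second, third and fourth kinds. To each piece we attach a region outside which its spline vanishes. For a leaf $e$ this is $D_0(e)$. For the other pieces it is the union of the sets $D_0(w)$ over the nodes of $\Psi_{\tin}$, with $\Box(x,\tout)$ removed in the case of a jump. The removal is allowed because no closed node of generation $\tout$ has $D_0(w)$ meeting $\Box(x,\tout)$.

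These regions have bounded overlap. For leaves this was shown in the proof of Lemma \ref{lem:value}. The other regions lie in the disjoint annuli $A$, and at most $C$ chains pass through each gap.

Each region is a union of $O(1)$ intervals of the Z-order, and none depends on $f$. In the one-time work we sort the endpoints of these intervals, and record the $O(1)$ pieces present between consecutive endpoints. Given $y\in[0,\infty)^n$, a binary search finds the pieces whose regions contain $y$; for other $y$ there are none. Each piece is differentiated at $y$ in $O(1)$ operations, using the first formula in \eqref{eq:U} for the transitions. All the data structures have size $O(N)$. This completes the proof of Theorem \ref{thm:main}.

For Corollary \ref{cor:min}, run the algorithm with a smaller tolerance $\eps'$. The function $(F+F^*)/2$ interpolates $f$, so its seminorm is at least $\|F^*\|$, while $\|F\|\le(1+\eps')\|F^*\|$. Since $L^p$ with values in a Euclidean space is uniformly convex, $\|F-F^*\|\le\eps\|F^*\|$ once $\eps'$ is small enough in terms of $\eps$ and $p$.

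\end{document}
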